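\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\HP}{\mathbb HP}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
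\DeclareMathOperator{\Int}{int}

\title[Almost nonnegative curvature on exotic spheres]{Almost nonnegative curvature on exotic \((8k-1)\)-spheres that bound parallelisable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every homotopy sphere of dimension \(8k-1\) that bounds a parallelisable manifold admits almost nonnegative sectional curvature. This was known in dimensions \(7\) and \(15\). It follows that the analogue for almost nonnegative curvature of Wraith's theorem on positive Ricci curvature holds in every dimension \(n\ge5\) with \(n\not\equiv3\pmod8\). In the remaining dimensions we obtain a subgroup of index two. The proof applies the lifting theorem of Searle and Wilhelm twice, first for an orthogonal group and then for a symplectic group. The smooth structure is read off from a knotted homotopy \(7\)-sphere in \(S^{12}\), which appears as a singular stratum of the second orbit space.
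\end{abstract}
\maketitle

\section{Introduction and results}

A closed manifold admits \emph{almost nonnegative curvature} if, for every \(\varepsilon>0\), it carries a Riemannian metric with \(\sec\ge-\varepsilon\) and \(\operatorname{diam}\le1\). It is not known which exotic spheres have this property. For Ricci curvature, Wraith \cite{Wr} showed that a homotopy sphere has a metric with \(\operatorname{Ric}>0\) whenever it bounds a parallelisable manifold. His proof is by surgery, and does not give a lower bound on sectional curvature. One may ask whether the same spheres are almost nonnegatively curved. Schwachh\"ofer and Tuschmann \cite{ST} proved this for the Kervaire spheres, which have actions of cohomogeneity one. In dimensions \(4m-1\), where most of these spheres live, it has been known for two values of \(m\). Searle and Wilhelm \cite{SW} treated dimensions \(7\) and \(15\) by lifting curvature from orbit spaces. These are the two dimensions in which the quaternions and the octonions provide the sphere bundles and group actions studied by Davis \cite{Da2}. In dimension \(7\), nonnegative curvature was obtained on one exotic sphere by Gromoll and Meyer \cite{GM}, on the Milnor spheres by Grove and Ziller \cite{GZ}, and in general by Goette, Kerin and Shankar \cite{GKS}.

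In recent preprints, gluing methods have produced exotic spheres of positive sectional curvature. He, Liu and Yau \cite{HLY} treat all homotopy \(7\)-spheres. Further examples, in infinitely many dimensions, appear in \cite{GG1,CDZ,GG2,GG3,LLY}. These examples are obtained from equivariant maps into \(S^3\), whose existence is governed by the homotopy groups of \(S^3\). To our knowledge, there is no dimension \(4m-1>7\) in which they are known to include all boundaries of parallelisable manifolds.

Let \(\Theta_n\) be the group of oriented homotopy \(n\)-spheres, \(n\ge5\), and let \(bP_{n+1}\subset\Theta_n\) consist of those that bound parallelisable manifolds. By Kervaire and Milnor \cite{KM}, the group \(bP_{n+1}\) is trivial for even \(n\), and is generated by the Kervaire sphere, of order at most two, for \(n\equiv1\pmod4\). The group \(bP_{4m}\) is finite cyclic. It is generated by the Milnor sphere, and the boundary of a parallelisable manifold of signature \(8r\) represents \(r\) times this generator. Its order grows rapidly: \(bP_8\), \(bP_{16}\) and \(bP_{24}\) have orders \(28\), \(8128\) and \(1448424448\).

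\begin{theoremA}
For every \(k\ge2\), every homotopy \((8k-1)\)-sphere that bounds a parallelisable manifold admits almost nonnegative curvature. The metrics may be chosen invariant under an action of \(\Sp(k-1)\) of cohomogeneity at most \(13\).
\end{theoremA}

A simpler form of the argument applies in the other dimensions congruent to \(3\) modulo \(4\).

\begin{theoremB}
For every \(k\ge1\), every even multiple of the Milnor sphere of dimension \(8k+3\) admits almost nonnegative curvature.
\end{theoremB}

\begin{corollaryC}
Let \(\Sigma\) be a homotopy sphere of dimension \(n\ge5\) that bounds a parallelisable manifold. If \(n\not\equiv3\pmod8\), then \(\Sigma\) admits almost nonnegative curvature. For every \(n\), so does \(\Sigma\mathbin\#\Sigma\).
\end{corollaryC}

Almost nonnegative curvature is not preserved by connected sums in general, so every element of \(bP_{8k}\) needs its own metrics. We do not settle the odd multiples of the Milnor sphere in dimension \(8k+3\); see Remark~\ref{rem:odd}.

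The proof of Theorem~A has a geometric part and a topological part. The geometric part exploits the fact that both \(\SO(4k)\) and its subgroup \(\Sp(k)\) act transitively on \(S^{4k-1}\). We start from a linear action of \(\SO(4k-1)\) on \(S^{8k-1}\) whose orbit space is a \(4\)-disk, and induce it up to \(\SO(4k)\). The bundle of principal orbits then acquires the structure group \(\SO(3)\), and can be twisted by any \(j\in\pi_3(\SO(3))\) without changing the orbit space. By \cite{SW}, the twisted manifold is almost nonnegatively curved, and hence so is its quotient by \(\Sp(k)\). The topological part shows that this second quotient is also the orbit space of an \(\Sp(k-1)\)-action on \(\pm j\) times the Milnor sphere. Its deepest stratum is a homotopy \(7\)-sphere knotted in \(S^{12}\). Using the Gromoll--Meyer sphere and a theorem of Haefliger, we identify this knot with a Brieskorn knot. A second application of \cite{SW} completes the proof.

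Comparing an exotic manifold with a standard one that has the same orbit space is the method of \cite{SW}, developed further by Rajan and Wilhelm \cite{RW} and by Cavenaghi and Speran\c ca \cite{CS}. What we add is the change of group between two liftings, and the identification of the resulting spheres.

Section~\ref{sec:orbit} collects the operations on group actions that preserve almost nonnegative curvature. Section~\ref{sec:models} describes our actions by matrix-valued functions, and Section~\ref{sec:spheres} shows when such a function yields a homotopy sphere. In Section~\ref{sec:twist} we introduce the twisted examples, and in Section~\ref{sec:knot} we determine their knots. The main results are proved in Section~\ref{sec:proofs}.

\section{Orbit spaces and almost nonnegative curvature}\label{sec:orbit}

This section contains all the Riemannian geometry that we need. Groups are compact connected Lie groups, and a \(G\)-manifold is a closed connected manifold with a smooth \(G\)-action.

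\begin{definition}
A \(G\)-manifold \(M\) has \emph{property} (A) if, for every \(\varepsilon>0\), it has an invariant metric for which the Alexandrov space \(M/G\) has curvature at least \(-\varepsilon\) and diameter at most \(1\).
\end{definition}

\begin{theorem}[{Searle--Wilhelm \cite[Theorem~B]{SW}}]\label{thm:SW}
If a \(G\)-manifold has property \textup{(A)}, then for every \(\varepsilon>0\) it has a \(G\)-invariant metric with \(\sec\ge-\varepsilon\) and \(\operatorname{diam}\le1\).
\end{theorem}

The theorem is stated in \cite{SW} for effective actions. The general case follows on dividing by the kernel.

We call two \(G\)-manifolds \(M'\) and \(M\) \emph{locally equivalent} if there is a homeomorphism \(M'/G\to M/G\) which, near each point, is induced by an equivariant diffeomorphism between invariant open sets.

\begin{lemma}\label{lem:moves}
Let \(K\) be a closed connected subgroup of \(G\).
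\begin{enumerate}
\item A \(G\)-manifold with property \textup{(A)} has property \textup{(A)} as a \(K\)-manifold.
\item A \(K\)-manifold \(M\) has property \textup{(A)} if and only if the \(G\)-manifold \(G\times_KM\) does.
\item Property \textup{(A)} is preserved by local equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:SW}, since lower curvature bounds and upper diameter bounds pass to quotients by compact groups of isometries.

For (2), let \(G\times K\) act on \(G\times M\) by \((g,k)(h,x)=(ghk^{-1},kx)\). Each factor acts freely, and the two quotients are \(M\) and \(G\times_KM\). Suppose that one of them is given an invariant metric. Choose an invariant metric on \(G\times M\), and redefine it on the orthogonal complement of the fibres so that the projection becomes a Riemannian submersion. The new metric is invariant and descends to the other quotient. Both orbit spaces are then isometric to \((G\times M)/(G\times K)\).

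Part (3) is the comparison principle of \cite{SW,RW}, and we include a proof. Let \(g\) be an invariant metric on \(M\), and let \(\psi_i\) be equivariant diffeomorphisms as in the definition, whose domains cover \(M'\). Using an invariant partition of unity, take a convex combination of the metrics on \(T^*M'\) dual to the \(\psi_i^*g\). This defines an invariant metric \(g'\) on \(M'\). Over the principal stratum, the dual of the quotient metric is the restriction of the dual metric to covectors that annihilate the orbits. This restriction is the same for all \(i\). Hence the principal strata of \((M',g')/G\) and \((M,g)/G\) are isometric. They are dense and convex, so the orbit spaces are isometric.
\end{proof}

\section{Hermitian models}\label{sec:models}

All our manifolds are pullbacks of linear multiaxial actions, in the sense of Davis \cite{Da1}. We set up this construction in an elementary form.

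Let \(\mathbb F\) be \(\R\) or \(\HH\), and write \(G_N\) for \(\SO(N)\) or \(\Sp(N)\), respectively. Let \(\Herm_r(\mathbb F)\) be the real vector space of Hermitian \(r\times r\) matrices.

\begin{definition}
A \emph{model} of size \(r\) over \(\mathbb F\) is a smooth map \(H\colon\R^l\to\Herm_r(\mathbb F)\) such that
\[
X(H)=\{w\in\R^l:H(w)\ge0\}
\]
is compact and connected, and such that the following condition holds at every \(w\in X(H)\):
\begin{equation}\label{eq:regular}
\xi\longmapsto dH_w(\xi)|_{\ker H(w)}\quad\text{maps \(\R^l\) onto the Hermitian forms on }\ker H(w).
\end{equation}
Two models \(H,H'\) are \emph{locally congruent} if \(X(H)=X(H')\) and, near each point of this set, \(H'=R^*HR\) for a smooth invertible matrix \(R\).
\end{definition}

For \(N\ge1\), with \(N>r\) if \(\mathbb F=\R\), put
\[
M_N(H)=\{(w,Y)\in\R^l\times\Mat_{N\times r}(\mathbb F):Y^*Y=H(w)\}.
\]
The image of the differential of \(Y\mapsto Y^*Y\) consists of the Hermitian forms whose restriction to \(\ker Y\) vanishes. Thus \eqref{eq:regular} shows that \(M_N(H)\) is a closed smooth manifold. The group \(G_N\) acts on it by left multiplication on \(Y\), and \(w\) identifies the orbit space with the set of points of \(X(H)\) at which \(H\) has rank at most \(N\).

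Let \(\mathcal A_r\subset\Herm_r(\HH)\) be the subspace of matrices with purely imaginary entries. For a real model \(Q\), define
\[
Q^{\HH}\colon\R^l\times\mathcal A_r\to\Herm_r(\HH),
\qquad Q^{\HH}(w,A)=Q(w)+A.
\]

\begin{lemma}\label{lem:models}
\leavevmode
\begin{enumerate}
\item \(M_{N+1}(H\oplus1)\cong G_{N+1}\times_{G_N}M_N(H)\).
\item If \(H\) and \(H'\) are locally congruent, then \(M_N(H)\) and \(M_N(H')\) are locally equivalent.
\item If \(Q\) is a real model, then \(Q^{\HH}\) is a quaternionic model, \(X(Q^{\HH})\) deformation retracts onto \(X(Q)\), and \(M_{4k}(Q)\cong M_k(Q^{\HH})\) as \(\Sp(k)\)-manifolds.
\end{enumerate}
\end{lemma}

\begin{proof}
The last column of \(Y\) is an equivariant map from \(M_{N+1}(H\oplus1)\) to the sphere \(G_{N+1}/G_N\), with fibre \(M_N(H)\). This gives (1). For (2), use the maps \((w,Y)\mapsto(w,YR(w))\).

For (3), note that \(Q(w)+A\ge0\) implies \(Q(w)\ge0\). Hence \(X(Q^{\HH})\) is compact, and scaling \(A\) retracts it onto \(X(Q)\). Suppose that \eqref{eq:regular} fails at \((w,A)\). Then there is a nonzero Hermitian matrix \(B\), orthogonal to the image of \(dQ^{\HH}\), with \((Q(w)+A)B=0\). Since \(B\perp\mathcal A_r\), the matrix \(B\) is real. Taking real parts gives \(Q(w)B=0\), which contradicts \eqref{eq:regular} for \(Q\) at \(w\). Finally, under \(\R^{4k}=\HH^k\), the real Gram matrix of the columns of \(Y\) is the real part of \(Y^*Y\). Thus \((w,Y)\mapsto(w,Y^*Y-Q(w),Y)\) is the required diffeomorphism.
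\end{proof}

\section{Homotopy spheres from models of corank two}\label{sec:spheres}

We now give a condition under which a quaternionic model can be replaced by one of size two, and identify the resulting manifolds. The relation between biaxial actions, knots and signatures is classical; see \cite{Da1,DH}. We prove the version that we use.

Let \(\Sigma\) be an oriented, stably framed homotopy sphere of dimension \(4m-1\), and let \(W\) be a compact oriented manifold with boundary \(\Sigma\). The framing defines relative Pontryagin classes \(\bar p_i\in H^{4i}(W,\Sigma;\Q)\). By the signature theorem, the \emph{signature defect}
\[
\delta=\sign W-\langle L_m(\bar p_1,\dots,\bar p_m),[W,\Sigma]\rangle
\]
does not depend on \(W\). If the framing extends over \(W\), then \(\delta=\sign W\).

Let \(d\in\{3,7\}\), and let \(H\) be a quaternionic model of size \(r\) on \(\R^{d+6}\) whose kernel has dimension at most two on \(X=X(H)\). Let \(\Sigma\subset X\) be the set where this dimension equals two. Near \(\Sigma\), the two smallest eigenvalues of \(H\) determine a smooth quaternionic plane bundle \(E\). A \emph{frame} is an orthonormal trivialisation of \(E\) near \(\Sigma\). In a frame,
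\begin{equation}\label{eq:normal}
H|_E=\tau I+\varphi,\qquad \tau\in\R,\quad\varphi\in\R^5,
\end{equation}
where \(\R^5\) is the space of traceless matrices in \(\Herm_2(\HH)\), normed so that \(\varphi\) has eigenvalues \(\pm|\varphi|\). By \eqref{eq:regular}, \(\Sigma\) is a closed \(d\)-manifold and \((\tau,\varphi)\) are normal coordinates along it. In particular, a frame determines a stable framing of \(\Sigma\subset\R^{d+6}\).

In these coordinates, \(X=\{\tau\ge|\varphi|\}\). Near a point of \(X\) with one-dimensional kernel, the least eigenvalue \(h\) of \(H\) is smooth, \(dh\ne0\), and \(H\) is congruent to \(\diag(h,1,\dots,1)\). Thus \(X\) is a topological manifold with boundary, smooth away from \(\Sigma\), and its interior is \(\{H>0\}\). We call a frame \emph{extendible} if the map \(\varphi/|\varphi|\), defined on \(\partial X\setminus\Sigma\) near \(\Sigma\), extends to a continuous map \(\partial X\setminus\Sigma\to S^4\).

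\begin{proposition}\label{prop:spheres}
Suppose that \(X\) is contractible, that \(\partial X\) and \(\Sigma\) are homotopy spheres, and that there is an extendible frame, with signature defect \(\delta\). Then there is a quaternionic model \(F\) of size two such that \(H\) is locally congruent to \(F\oplus I_{r-2}\). For every \(N\ge1\), the manifold \(M_N(F)\) is a homotopy \((8N+d)\)-sphere and bounds a parallelisable manifold of signature \(\pm\delta\).
\end{proposition}

\begin{proof}
\emph{Step 1: the model \(F\).}
Extend \(\varphi\) from a neighbourhood of \(\Sigma\) to a smooth map \(\R^{d+6}\to\R^5\) that has \(0\) as a regular value and has no zeros on \(\partial X\setminus\Sigma\). Extend \(\tau\) by using a partition of unity to combine the following functions: the given \(\tau\) near \(\Sigma\), the function \(|\varphi|+h\) near \(\partial X\setminus\Sigma\), the function \((1+|\varphi|^2)^{1/2}\) on \(\Int X\), and \(-1\) outside \(X\). Put \(F=\tau I+\varphi\). Its least eigenvalue \(\tau-|\varphi|\) is positive on \(\Int X\), negative outside \(X\), and equal to \(h\) near \(\partial X\). Moreover, \(F=H|_E\) near \(\Sigma\). Hence \(F\) is a model and \(F\oplus I_{r-2}\) is locally congruent to \(H\).

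\emph{Step 2: \(M=M_N(F)\) is a homotopy sphere.}
Let \(\pi(Y)\in\R^5\) be the traceless part of \(Y^*Y\). The subset \(\{Y=0\}\) of \(M\) is a copy of \(\Sigma\), and \(Y\) is a normal coordinate along it. Consider
\[
q\colon M\setminus\Sigma\to S^{8N-1},\qquad q(w,Y)=Y/|Y|.
\]
Let \(S_i\subset S^{8N-1}\) be the set of matrices of rank \(i\), and put \(M_i=q^{-1}(S_i)\), for \(i=1,2\). The map \(2\pi\) makes \(S_1\) a fibre bundle over \(S^4\), and \(S_2\) a fibre bundle over \(\Int D^5\). The spaces \(M_1\) and \(M_2\) are their pullbacks under the two maps
\[
\varphi/\tau\colon\partial X\setminus\Sigma\to S^4,
\qquad
\varphi/\tau\colon\Int X\to\Int D^5.
\]
Both maps are homotopy equivalences. For the first, note that \(\partial X\setminus\Sigma\) is simply connected and, by Alexander duality, has the homology of a meridian \(4\)-sphere. Hence \(q\colon M_i\to S_i\) is a homotopy equivalence for \(i=1,2\).

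The normal space to \(S_1\) at \(Y\) is \(\operatorname{Hom}(\ker Y,(\operatorname{im}Y)^\perp)\). Such variations do not change \(Y^*Y\) to first order, so they are tangent to \(M\), and \(q\) is transverse to \(S_1\). By the Thom isomorphism and the five lemma, \(q\) is a homology equivalence. It is the identity on a normal sphere of \(\Sigma\), so the Mayer--Vietoris sequence of \(M=(\Sigma\times D^{8N})\cup(M\setminus\Sigma)\) shows that \(M\) is a homology sphere.

If \(N=1\), then \(M\setminus\Sigma=M_1\simeq S^7\). If \(N\ge2\), then \(M_2\simeq\Sp(N)/\Sp(N-2)\). In either case, \(M\) has a simply connected open subset whose complement has codimension at least four. Thus \(M\) is a homotopy sphere.

\emph{Step 3: a parallelisable coboundary.}
Set
\[
P=\{(w,Y):\pi(Y)=\varphi(w),\ |Y|^2\le2\tau(w)\},
\qquad
Z=\{w\in X:\varphi(w)=0\}.
\]
The map \(\pi\) is a submersion away from \(Y=0\), and \(0\) is a regular value of \(\varphi\). Hence \(P\) is a compact manifold with trivial normal bundle in Euclidean space, and \(\partial P=M\). Similarly, \(Z\) is a compact framed manifold whose framed boundary is \(\Sigma\). Therefore \(\sign Z=\pm\delta\).

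On \(P\) we have \(Y^*Y=tI+\varphi(w)\) with \(|\varphi(w)|\le t\le\tau(w)\). Rescaling the singular values of \(Y\) so that \(t\) decreases to \(|\varphi(w)|\) gives a deformation retraction of \(P\) onto
\[
P_0=\{(w,Y):w\in X,\ Y^*Y=|\varphi(w)|I+\varphi(w)\}.
\]
The projection \(P_0\to X\) is an oriented \(S^{4N-1}\)-bundle over \(X\setminus Z\), and is bijective over \(Z\). Its mapping cylinder is contractible, so the Thom isomorphism gives
\begin{equation}\label{eq:homology}
\widetilde H_{i+4N}(P)\cong H_{i+1}(X,Z)\cong\widetilde H_i(Z).
\end{equation}
Here a cycle \(a\) in \(Z\) corresponds to the preimage in \(P_0\) of a chain in \(X\) with boundary \(a\). In particular, \(P\) is connected. Since it is stably parallelisable and has nonempty boundary, it is parallelisable.

\emph{Step 4: the signature.}
Write \(\dim Z=2i\), so that \(\dim X=2i+5\). Let \(a,b\) be transverse \(i\)-cycles in \(\Int Z\). Near them, \(\varphi\) identifies \(X\) with an open subset of \(Z\times\R^5\), and \(Y\) identifies \(P\) with an open subset of \(Z\times(\HH^N\oplus\HH^N)\). Choose chains in \(\Int X\) bounded by \(a\) and \(b\) which leave \(Z\) in the directions \(\diag(1,-1)\) and \(\diag(-1,1)\), respectively. Since \(2(i+1)<\dim X\), we may assume that these chains meet only in \(a\cap b\). Near the points over \(a\cap b\), their preimages in \(P_0\) are
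\[
a\times(\HH^N\oplus0)\qquad\text{and}\qquad b\times(0\oplus\HH^N).
\]
The intersection number of these preimages is therefore \(\pm a\cdot b\), with a sign independent of \(a\) and \(b\). By \eqref{eq:homology}, \(\sign P=\pm\sign Z=\pm\delta\).
\end{proof}

\section{Twisted models and the Gromoll--Meyer sphere}\label{sec:twist}

In this section we construct the models used for Theorem~A and determine the smooth structure of their corank-two loci.

\subsection{The twisted models}
For \(w=(a,b)\in\R^2\times\R^2\), put
\[
F_0(w)=\frac{1-|b|^2}{2}\,I+\begin{pmatrix}a_1&a_2\\a_2&-a_1\end{pmatrix},
\qquad Q_0=F_0\oplus1.
\]
These are real models, and \(\Delta=X(Q_0)=\{2|a|\le1-|b|^2\}\) is a convex \(4\)-disk. Eliminating \(a\) gives
\begin{equation}\label{eq:linear}
M_n(F_0)\cong\{(b,Y):|b|^2+|Y|^2=1\}=S^{2n+1},
\end{equation}
with a linear action of \(\SO(n)\).

Fix \(j\ge1\) and a smooth map \(R\colon\R^4\setminus\{0\}\to\SO(3)\) representing \(j\in\pi_3(\SO(3))\cong\Z\). Choose a smooth map \(Q_j\colon\R^4\to\Herm_3(\R)\) that is positive definite on \(\Int\Delta\) and equals \(R^TQ_0R\) outside a closed ball \(B\subset\Int\Delta\) containing the origin in its interior. Then \(Q_j\) is a model, locally congruent to \(Q_0\).

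We also require that, on \(\Delta\), the map \(Q_j\) avoids the scalar matrices and is transverse to the set of matrices whose least eigenvalue is double. These sets have codimensions five and two. Both requirements already hold near \(\partial\Delta\), by \eqref{eq:regular}. They can therefore be met by a small perturbation supported in \(\Int\Delta\), after enlarging \(B\) to a larger smoothly embedded ball.

Let \(H_j=Q_j^{\HH}\). This is a quaternionic model of size three on \(\R^4\times\mathcal A_3=\R^{13}\), and it vanishes nowhere. Put \(X_j=X(H_j)\), and let \(\Sigma_j\subset X_j\) be its corank-two locus. The group \(\SO(3)=\operatorname{Aut}(\HH)\) acts on \(\mathcal A_3\), and hence on \(\Sigma_j\).

\begin{lemma}\label{lem:X}
The space \(X_j\) is contractible, and \(\partial X_j\) is a homotopy \(12\)-sphere.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:models}(3), \(X_j\) is contractible, so its boundary is a homology sphere. The fibre of \(X_j\) over a point of \(\Int\Delta\) is a convex body in \(\mathcal A_3=\R^9\) with \(0\) in its interior. The part of \(\partial X_j\) over \(\Int\Delta\) is thus homeomorphic to \(\Int\Delta\times S^8\). If \(w\in\partial\Delta\) and \(Q_j(w)+A\ge0\), then \(A\) annihilates \(\ker Q_j(w)\), and so lies in a subspace of dimension at most three. The rest of \(\partial X_j\) therefore has dimension at most six. By general position, \(\partial X_j\) is simply connected.
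\end{proof}

The positive semidefinite matrices of rank one form a submanifold \(\mathcal N\cong\HP^2\times(0,\infty)\) of \(\Herm_3(\HH)\). Its normal bundle is pulled back from the bundle \(\eta\to\HP^2\) whose fibre at a line \(\ell\) is the space of Hermitian forms on \(\ell^\perp\). In particular, \(\eta\) is a stable inverse of \(T\HP^2\).

\begin{lemma}\label{lem:W}
There is a compact spin \(8\)-manifold \(W_j\) with boundary \(\Sigma_j\), to which the \(\SO(3)\)-action extends. It is embedded in \(\R^{13}\times[0,\infty)\) with normal bundle \(g^*\eta\), for a map \(g\colon W_j\to\HP^2\). On \(\Sigma_j\), the map \(g\) is the image line of \(H_j\), and the identification of the normal bundle is induced by \(dH_j\).
\end{lemma}

\begin{proof}
Let
\[
W_j=\{(w,A,s):s\ge0,\ H_j(w,A)-sI\in\mathcal N\}.
\]
By the choice of \(Q_j\), the map \((w,s)\mapsto Q_j(w)-sI\) is nonzero and satisfies \eqref{eq:regular} wherever \(s\ge0\) and its value is positive semidefinite. The proof of Lemma~\ref{lem:models}(3) gives the same for \(H_j-sI\). Thus \(W_j\) is compact and is a transverse preimage of \(\mathcal N\). It is spin because \(\HP^2\) is \(3\)-connected.
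\end{proof}

\subsection{An integral Eells--Kuiper invariant}
Let \(\Sigma\) be an oriented homotopy \(7\)-sphere with a nontrivial \(\SO(3)\)-action, and suppose that the action extends to a compact connected spin manifold \(W\) with boundary \(\Sigma\). Define
\[
\iota(\Sigma)=\frac{4\sign W-p_1^2[W]}{32},
\]
where \(p_1\) is lifted to \(H^4(W,\Sigma;\Q)\). For a closed spin \(8\)-manifold, the right-hand side equals \(-28\hat A\). The \(\hat A\)-genus of a closed connected spin manifold with a nontrivial circle action vanishes \cite{AH}. Hence \(\iota(\Sigma)\) does not depend on \(W\). Gluing \(W\) to a parallelisable coboundary shows, as in \cite{EK}, that \(\iota(\Sigma)\) is an integer and that
\begin{equation}\label{eq:EK}
[\Sigma]=\iota(\Sigma)\quad\text{in }\Theta_7=bP_8=\Z/28.
\end{equation}
The invariant \(\iota\) is additive under equivariant connected sums at fixed points.

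\begin{proposition}\label{prop:iota}
The manifold \(\Sigma_j\) is a homotopy \(7\)-sphere, and it can be oriented so that \(\iota(\Sigma_j)=j\).
\end{proposition}

\begin{proof}
\emph{Step 1: \(\Sigma_j\) as a regluing of \(S^7\).}
The elements of \(\mathcal N\) are the matrices \(v^*v\), where \(v\in\HH^3\) is a nonzero row vector. Hence
\[
\Sigma_j=\{(w,v):\operatorname{Re}(v^*v)=Q_j(w)\}/\Sp(1).
\]
With \(Q_0\) in place of \(Q_j\), we can normalise \(v_3=1\), and we obtain the unit sphere in \(\operatorname{Im}\HH\oplus\operatorname{Im}\HH\oplus\R^2\) with its linear action. Over \(\Int\Delta\), the orthonormal frame \(vQ_j^{-1/2}\) identifies each fibre with \(\Sp(1)\backslash\SO(4)\), on which \(\SO(3)\subset\SO(4)\) acts simply transitively from the right. Outside \(B\), the map \(v\mapsto vR\) identifies the manifolds belonging to \(Q_0\) and \(Q_j\), and it multiplies these frames by \(R\). Thus \(\Sigma_j\) is obtained from the linear \(S^7\) by regluing the principal \(\SO(3)\)-bundle over a \(4\)-ball by the class \(\pm j\in\pi_3(\SO(3))\).

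\emph{Step 2: twisted spheres.}
Let \(S^3\) act on \(V=\operatorname{Im}\HH\oplus\operatorname{Im}\HH\oplus\R\) by conjugation. Suppose that \(\theta\colon S(V)\to S^3\) is smooth and satisfies \(\theta(q\cdot y)=q\theta(y)q^{-1}\). Then \(\sigma_\theta(y)=\theta(y)^{-1}\cdot y\) is an equivariant diffeomorphism, and \(\sigma_{\theta\theta'}=\sigma_\theta\sigma_{\theta'}\); see \cite[Lemma~2.1]{GG2}. Up to equivariant diffeomorphism, the homotopy sphere
\[
T_\theta=D(V)\cup_{\sigma_\theta}D(V)
\]
depends only on the equivariant homotopy class of \(\pm\theta\). Moreover, \(T_{\theta\theta'}\) is the equivariant connected sum of \(T_\theta\) and \(T_{\theta'}\) at centres of disks.

The circle \(\{e^{it}\}\) fixes the \(2\)-sphere \(\{(xi,yi,z)\}\subset S(V)\), and this sphere meets every nonprincipal orbit. On it, \(\theta=e^{i\psi}\) for a real function \(\psi\). By equivariance, \(\psi(x,y,z)+\psi(-x,-y,z)\) is a constant multiple of \(2\pi\). After replacing \(\theta\) by \(\pm\theta\), we may assume that this constant is zero. The maps \(e^{is\psi}\), \(0\le s\le1\), then define an equivariant null-homotopy of \(\theta\) on the union of the nonprincipal orbits. By equivariant homotopy extension and smoothing, we may assume that \(\theta=1\) near this union.

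The principal part of \(S(V)\) is the product of \(\SO(3)\) with an open \(3\)-ball. On this ball, \(\theta\) is now a compactly supported map to \(S^3\), determined up to homotopy by its degree \(c\). We write \(T_c\) for \(T_\theta\). It is obtained from the linear \(S^7\) by regluing over a \(4\)-ball by the class \(\pm c\). By Step~1, \(\Sigma_j\cong T_{\pm j}\) equivariantly. In particular, \(\Sigma_j\) is a homotopy sphere. By Lemma~\ref{lem:W} and additivity, \(\iota(T_c)\) is defined for all \(c\), and
\[
\iota(T_c)=c\,\iota(T_1).
\]

\emph{Step 3: normalisation.}
The group \(S^3\times S^3\) acts freely on \(\Sp(2)\) by \(U\mapsto qU\diag(q',1)^{-1}\), with quotient \(S^4\). The Gromoll--Meyer sphere \(\Sigma_{GM}\) is the quotient by the diagonal subgroup. It is thus an associated linear \(S^3\)-bundle over \(S^4\), and by \cite{GM} it is Milnor's bundle of type \((2,-1)\). Right multiplication of the second column by unit quaternions commutes with \(S^3\times S^3\). It induces an \(\SO(3)\)-action on \(\Sigma_{GM}\) that extends to the disk bundle. The disk bundle has Euler number \(\pm1\) and \(p_1=\pm6\), so
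\[
\iota(\Sigma_{GM})=\pm\frac{4-36}{32}=\mp1.
\]
On the other hand, the diagonal action commutes with the principal action of the first-column bundle \(\Sp(2)\to S^7\), and covers the linear action on \(S^7=S(\R\oplus V)\). By \cite[Proposition~3.1 and Lemma~2.4]{GG1}, the quotient of such a bundle is \(T_\theta\) for some \(\theta\) as above. The disk coordinates \((\zeta,u)\mapsto u^{-1}\cdot\zeta\) used there take the residual principal action to the linear action. Hence \(\Sigma_{GM}\cong T_c\) equivariantly for some \(c\). Since \(\iota(T_1)\) is an integer, it equals \(\pm1\).
\end{proof}

\section{The knot type of the corank-two locus}\label{sec:knot}

To apply Proposition~\ref{prop:spheres} to \(H_j\), we need an extendible frame. We obtain one by identifying the knot \(\Sigma_j\subset\partial X_j\).

\subsection{Homotopy \(7\)-spheres in \(S^{12}\)}
Let \(\mathcal K\) be the group, under connected sum, of isotopy classes of oriented homotopy \(7\)-spheres smoothly embedded in \(S^{12}\); see \cite{Le}. We use the following case of Haefliger's classification.

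\begin{theorem}[Haefliger \cite{Ha1,Ha2}]\label{thm:Haefliger}
The group of isotopy classes of smooth embeddings \(S^7\to S^{12}\) is infinite cyclic.
\end{theorem}

Since \(\pi_6(\SO(5))=0\), every knot \(\Sigma\subset S^{12}\) has a normal framing, which we take to be compatible with the orientations. A framing defines a signature defect \(\delta\). It also identifies the boundary of the knot exterior \(C\) with \(\Sigma\times S^4\). Let \(v\) be the standard volume form of total volume one on \(S^4\). Extend \(v\) from a collar of \(\partial C\) to a closed form \(u\) on \(C\), and put
\[
\omega=\int_Cu^3.
\]
The extension exists, and \(\omega\) is independent of it, because \(C\) has the homology of \(S^4\). Both \(\delta\) and \(\omega\) are additive under connected sums of framed knots.

Changing the framing by \(\alpha\in\pi_7(\SO(5))\cong\Z\) amounts to adding an unknot with framing \(\alpha\). For this framed unknot, \(\omega\) is, up to sign, the cube of half the vertical Euler class of the \(S^4\)-bundle \(S(\xi_\alpha)\to S^8\). The square of the vertical Euler class is the pullback of \(p_2(\xi_\alpha)\). Hence \(\omega=\pm\frac14p_2(\xi_\alpha)[S^8]\), which is nonzero for \(\alpha\ne0\). There is therefore a unique constant \(c_0\) for which
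\[
\lambda=\tfrac18(\delta-c_0\omega)
\]
is independent of the framing. This defines a homomorphism \(\lambda\colon\mathcal K\to\R\).

\begin{lemma}\label{lem:Brieskorn}
Let \(j\ge1\), and let \(\Sigma\subset S^{12}\) be a knot with \(\lambda=j\) and \([\Sigma]=j\) in \(\Theta_7=\Z/28\). Then \(\Sigma\) has a framing with \(\delta=8j\) for which the projection \(\partial C\to S^4\) extends over \(C\).
\end{lemma}

\begin{proof}
Let \(f(z)=z_1^2+z_2^2+z_3^2+z_4^3+z_5^{6j-1}\), and let \(\kappa_j\) be the zero set of
\[
S^{12}\subset\mathbb C^5\times\R^3\longrightarrow\mathbb C\times\R^3,
\qquad(z,x)\longmapsto(f(z),x).
\]
This map frames \(\kappa_j\), and its normalisation extends the projection to \(S^4\) over the exterior. Pulling back \(v\) gives \(\omega=0\). The preimage of the nonnegative real axis is the Milnor fibre of \(f\), a framed coboundary. By Brieskorn \cite{Br}, \(\kappa_j\) is a homotopy sphere, and with a suitable orientation the Milnor fibre has signature \(8j\). Thus \(\delta=8j\), \(\lambda(\kappa_j)=j\), and \(\kappa_j\) represents \(j\) in \(\Theta_7\).

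By Theorem~\ref{thm:Haefliger}, the kernel of \(\mathcal K\to\Theta_7\) is cyclic. It contains \(28\kappa_1\), on which \(\lambda\) is nonzero. Hence \(\lambda\) is injective on this kernel, and \(\Sigma\) is isotopic to \(\kappa_j\).
\end{proof}

\subsection{The invariant of \(\Sigma_j\)}
We smooth \(\partial X_j\) by replacing, in the coordinates \eqref{eq:normal}, the cone \(\tau=|\varphi|\) by the graph of a smooth function of \(\varphi\) that equals \(|\varphi|\) outside a small ball. The result is a smooth hypersurface in \(\R^{13}\), which we identify with \(\partial X_j\) by projecting along \(\tau\). By Lemma~\ref{lem:X} and the vanishing of \(\Theta_{12}\) \cite{KM}, it is diffeomorphic to \(S^{12}\). We orient \(\Sigma_j\) as in Proposition~\ref{prop:iota} and regard it as an element of \(\mathcal K\).

Frames exist because \(\pi_6(\Sp(2))=0\). For any frame, \(\varphi\) is a normal coordinate for \(\Sigma_j\subset\partial X_j\). Since \(\Sp(2)\to\SO(5)\) is a covering, every normal framing of the knot arises in this way, up to homotopy. Any two oriented stable framings of \(S^{12}\) are homotopic on the complement of a point. Hence the signature defect of the framed knot is that of the frame.

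\begin{proposition}\label{prop:lambda}
We have \(\lambda(\Sigma_j)=\iota(\Sigma_j)\).
\end{proposition}

\begin{proof}
Let \(\mathcal V=\Sp(3)/\Sp(1)\) be the manifold of orthonormal pairs in \(\HH^3\). It is \(6\)-connected, \(H_7(\mathcal V)\cong\Z\), and it fibres over \(\HP^2\) by taking orthogonal complements. A frame gives a lift \(\tilde g\colon\Sigma_j\to\mathcal V\) of the map \(g|_{\Sigma_j}\) of Lemma~\ref{lem:W}. Put \(n=\tilde g_*[\Sigma_j]\in\Z\). We claim that
\begin{equation}\label{eq:linearinn}
\delta=8\iota(\Sigma_j)+c_1n,\qquad\omega=c_2n,
\end{equation}
with constants \(c_1,c_2\) that do not depend on the frame.

The pullback of \(\eta\) to \(\mathcal V\) is canonically trivial. Hence the Pontryagin classes of \(\HP^2\) lift to classes \(\bar p_i\in H^{4i}(\HP^2,\mathcal V;\Q)\), where the pair denotes the mapping cylinder. By Lemma~\ref{lem:W}, they pull back under \((g,\tilde g)\) to the relative Pontryagin classes of \((W_j,\Sigma_j)\). Since \(p(\HP^2)=1+2x+7x^2\) for a generator \(x\) of \(H^4\), the class \(\bar p_2-\frac74\bar p_1^2\) is the coboundary of a class in \(H^7(\mathcal V;\Q)\). Its value on \([W_j,\Sigma_j]\) is therefore a fixed multiple of \(n\). It follows that
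\[
\delta=\sign W_j-\frac{7\bar p_2-\bar p_1^2}{45}[W_j,\Sigma_j]
=\sign W_j-\frac14p_1^2[W_j]+c_1n.
\]
This is the first equation in \eqref{eq:linearinn}.

For the second, the kernel line of \(H_j\) defines a map \(k\colon C\to\HP^2\) on the knot exterior. Near \(\Sigma_j\), this line is the negative eigenline of \(\varphi\) in \(E\). Identify \(S^4\) with \(\HP^1\) by taking negative eigenlines, and define
\[
\Phi\colon\mathcal V\times S^4\to\HP^2,
\qquad\Phi\bigl((e_1,e_2),[t_1:t_2]\bigr)=[e_1t_1+e_2t_2].
\]
After a homotopy, \(k=\Phi\circ(\tilde g\times\mathrm{id})\) on a collar of \(\partial C\). Choose a closed \(4\)-form \(x\) on \(\HP^2\) with integral one over \(\HP^1\), and write \(y=\Phi^*x=v+d\beta\). For dimensional reasons, \(x^3=0\) and \(v^2=0\) as forms. Hence
\[
\gamma=\beta\wedge(y^2+y\wedge v)
\]
is a closed \(11\)-form on \(\mathcal V\times S^4\). Take \(u=k^*x-d(\chi\beta')\), where \(\beta'\) is the pullback of \(\beta\) to the collar, and \(\chi\) is supported in the collar and equals one near \(\partial C\). Stokes' theorem gives
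\[
\omega=\int_C\bigl(u^3-k^*x^3\bigr)=-\int_{\partial C}(\tilde g\times\mathrm{id})^*\gamma.
\]
This is a fixed multiple of \(n\), which proves \eqref{eq:linearinn}.

We conclude that \(8\lambda(\Sigma_j)-8\iota(\Sigma_j)=(c_1-c_0c_2)n\). The left-hand side is independent of the frame. The number \(n\) does depend on the frame, because \(\omega\) does. Hence both sides vanish.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

It remains to combine the topology of the last three sections with the operations of Section~\ref{sec:orbit}.

\begin{proof}[Proof of Theorem~A]
Fix \(k\ge2\) and \(j\ge1\). By Propositions~\ref{prop:iota} and~\ref{prop:lambda} and by \eqref{eq:EK}, the knot \(\Sigma_j\subset\partial X_j\) satisfies the hypotheses of Lemma~\ref{lem:Brieskorn}. Hence \(H_j\) has an extendible frame with signature defect \(8j\). By Lemma~\ref{lem:X} and Proposition~\ref{prop:spheres}, there is a model \(F\) of size two such that \(H_j\) is locally congruent to \(F\oplus1\), and \(M_{k-1}(F)\) is a homotopy \((8k-1)\)-sphere representing \(\pm j\) times the Milnor sphere.

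The round metric shows that the \(\SO(4k-1)\)-manifold \(M_{4k-1}(F_0)=S^{8k-1}\) of \eqref{eq:linear} has property (A). Lemmas~\ref{lem:moves} and~\ref{lem:models} now give property (A) for each of the following in turn:
\[
\begin{array}{lll}
\text{manifold}&\text{group}&\text{operation}\\ \hline
M_{4k}(Q_0)&\SO(4k)&\text{induction}\\
M_{4k}(Q_j)&\SO(4k)&\text{local equivalence}\\
M_k(H_j)&\Sp(k)&\text{restriction to a subgroup}\\
M_k(F\oplus1)&\Sp(k)&\text{local equivalence}\\
M_{k-1}(F)&\Sp(k-1)&\text{induction, in reverse.}
\end{array}
\]
By Theorem~\ref{thm:SW}, \(M_{k-1}(F)\) admits \(\Sp(k-1)\)-invariant metrics of almost nonnegative curvature. Its orbit space lies in \(X_j\), which has dimension \(13\). The sign of the class is changed by reversing orientation, and the positive multiples of the Milnor sphere exhaust the finite cyclic group \(bP_{8k}\).
\end{proof}

\begin{proof}[Proof of Theorem~B]
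For \((a,b)\in\R^5\times\R^4\), consider the quaternionic model
\[
H(a,b)=\tfrac12(1-|b|^2)I+a.
\]
As in \eqref{eq:linear}, \(M_k(H)\) is the sphere \(S^{8k+3}\) with a linear action, so it has property (A). The set \(X(H)\) is convex, \(\Sigma=\{a=0,\ |b|=1\}\) is a \(3\)-sphere, and \(\partial X(H)\setminus\Sigma\cong\Int D^4\times S^4\). The constant frame has signature defect zero.

Change this frame by \(24j\) times a generator of \(\pi_3(\Sp(2))\cong\pi_3(\SO(5))\). The third homotopy group of the space of degree-one self-maps of \(S^4\) is the stable stem \(\pi_3^s\cong\Z/24\). Hence the corresponding map \(S^3\times S^4\to S^4\) extends over \(D^4\times S^4\), and the new frame is extendible. The relative class \(\bar p_1\) of the \(4\)-disk is \(\pm48j\), so \(\delta=\mp16j\). Proposition~\ref{prop:spheres} gives a model \(F\), locally congruent to \(H\), for which \(M_k(F)\) represents \(\pm2j\) times the Milnor sphere. Lemma~\ref{lem:moves}(3) and Theorem~\ref{thm:SW} complete the proof.
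\end{proof}

\begin{proof}[Proof of Corollary~C]
If \(n\) is even, then \(\Sigma\) is standard. If \(n\equiv1\pmod4\), then \(\Sigma\) is standard or is the Kervaire sphere, which is covered by \cite{ST}. The case \(n=7\) is in \cite{SW}, and the other dimensions \(n\equiv7\pmod8\) follow from Theorem~A. In all these cases, the conclusion applies to \(\Sigma\mathbin\#\Sigma\) as well. For \(n\equiv3\pmod8\), apply Theorem~B to \(\Sigma\mathbin\#\Sigma\).
\end{proof}

\begin{remark}\label{rem:odd}
For \(d=3\), the manifold \(Z\) in the proof of Proposition~\ref{prop:spheres} is a spin \(4\)-manifold bounded by \(S^3\). By Rokhlin's theorem, its signature is divisible by \(16\). Thus that proposition cannot produce an odd multiple of the Milnor sphere in dimension \(8k+3\). We do not know whether these spheres admit almost nonnegative curvature, even in dimension \(11\). In that dimension, the even multiples carry positive curvature by work of Deng, Hu and Zhang; see \cite[\S1]{GG2}.
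\end{remark}

\end{document}
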